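\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\bN}{\mathbb N}\newcommand{\bZ}{\mathbb Z}\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Cum}{Cum}

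\begin{document}

\title{Central Limit Theorems for Higher-Rank Modular Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F67, Secondary: 11F75, 37A17, 60F05}
\keywords{Modular symbols, divergent orbits, multiple decorrelation}

\begin{abstract}
We prove that the periods of a cusp form on $\SL_n$, $n\ge3$, over the modular symbols of determinant $D$ obey a central limit theorem as $D\to\infty$, with no average over $D$. For $\SL_3$, a random modular symbol becomes an isotropic Gaussian vector in cuspidal homology, and we compute its variance. The proof combines multiple decorrelation along divergent flats with expansion in $\SL_2(\bZ/q\bZ)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a congruence subgroup of $\SL_3(\bZ)$, acting on $S:=\SL_3(\bR)/\SO(3)$. For $D\in\bN$, let $\cM_D^*$ be the set of integer matrices of determinant $D$ with primitive columns. Each $g\in\cM_D^*$ determines a maximal flat
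\[
\big\{g\diag(e^{-s_1},e^{-s_2},e^{-s_3})\SO(3):\ s_1+s_2+s_3=\ln D\big\},
\]
which we orient by $(s_1,s_2)$. Its projection to $\Gamma\backslash S$ is the \emph{modular symbol} $[g]$ of Ash and Rudolph \cite{AR}. These surfaces take the place of the geodesics joining two cusps of a modular curve. They span the second rational homology of $\Gamma\backslash S$ relative to the boundary, and they are used to compute Hecke operators \cite{AGG}.

The cuspidal cohomology $H^2_{\rm cusp}(\Gamma,\bR)$ is represented by the real harmonic cuspidal $2$-forms $\omega$ on $\Gamma\backslash S$. We give $S$ the metric $\tr(Z^2)$ on the space $\fp$ of traceless symmetric matrices, and write $\|\omega\|^2$ for the mean value of $|\omega|^2$ on $\Gamma\backslash S$. Our first result describes the numbers $\int_{[g]}\omega$ as $g$ runs over the finite set $\Gamma\backslash\cM_D^*$.

\begin{theorem}\label{th:1}
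Let $\omega\ne0$ be a real harmonic cuspidal $2$-form on $\Gamma\backslash S$. Then for every $\xi\in\bR$,
\[
\frac{\big|\{g\in\Gamma\backslash\cM_D^*:\ \int_{[g]}\omega<\xi\ln D\}\big|}{|\Gamma\backslash\cM_D^*|}
\longrightarrow\frac1{\sqrt{2\pi}\,\sigma}\int_{-\infty}^\xi e^{-t^2/(2\sigma^2)}\,dt
\]
as $D\to\infty$ through all integers, where
\[
\sigma^2=\tfrac34\,\|\omega\|^2 .
\]
\end{theorem}

By the Cram\'er--Wold theorem, $[g]/\ln D$ therefore converges in law to a rotation-invariant Gaussian vector in the dual of $H^2_{\rm cusp}(\Gamma,\bR)$. In particular, a non-zero cuspidal class vanishes on only $o(|\Gamma\backslash\cM_D^*|)$ of the symbols of determinant $D$.

Theorem \ref{th:1} comes from a result valid in every rank. Let $n\ge3$, let $\Gamma$ be a congruence subgroup of $\SL_n(\bZ)$, and let $\mu$ be the invariant probability measure on $X:=\Gamma\backslash\SL_n(\bR)$. Define $\cM_D^*$ as before, and put
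\[
a(s):=\diag(e^{-s_1},\dots,e^{-s_n}),\qquad \fa_L:=\{s\in\bR^n:\ s_1+\dots+s_n=L\}.
\]
We equip $\fa_L$ with the measure $ds=ds_1\cdots ds_{n-1}$. For a real-valued cusp form $\phi$ on $X$ and an integer matrix $g$ of determinant $D$, set
\[
P_\phi(g):=\int_{\fa_{\ln D}}\phi(g\,a(s))\,ds,\qquad
\sigma_\phi^2:=\int_{\fa_0}\int_X\phi(x\,a(t))\,\phi(x)\,d\mu(x)\,dt .
\]

\begin{theorem}\label{th:2}
Let $g$ be uniformly distributed on $\Gamma\backslash\cM_D^*$. As $D\to\infty$, the random variable
\[
P_\phi(g)\big/(\ln D)^{(n-1)/2}
\]
converges in distribution to the centred normal law with variance $\sigma_\phi^2/(n-1)!$, and its second moment converges to this variance. If $\phi\neq0$ is right $\SO(n)$-invariant, for instance a Maass cusp form, then $\sigma_\phi>0$.
\end{theorem}

For $n=2$, normal laws with an average over the denominator were proved by Petridis and Risager \cite{PR1,PR2}. Extensions and other proofs, all in rank one, appear in \cite{Nor,Con,LS,BD}. Mazur and Rubin \cite{MR} conjectured that a single denominator suffices, and this was recently proved by Kim and Lee \cite{KL}. Theorem \ref{th:1} is the counterpart of that conjecture for $\SL_3$.

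For $n\ge3$, David and Shapira \cite{DS} showed that divergent diagonal orbits of a certain type equidistribute, which is a law of large numbers for their periods. We know of no earlier limit law or variance asymptotic in higher rank, even on average over $D$.

One of our inputs is the flattening theorem for $\SL_2(\bZ/q\bZ)$, quoted as Theorem~\ref{th:flat}. It is due to Bourgain, Gamburd and Sarnak \cite{BGS} for square-free $q$, and is taken from Zhang's preprint \cite{Zh} for general $q$. The square-free case suffices when $D$ is confined to a set of density one containing all square-free integers (Remark \ref{r:sqfree}).

\section{Outline of the Argument}

Until Section \ref{s:end}, we work with the set $\cM_D$ of all integer matrices of determinant $D$, because $\SL_n(\bZ)$ acts on it from the right. Put $L:=\ln D$. The period is the integral of the random field
\[
F_s(g):=\phi(g\,a(s)),\qquad s\in\fa_L,
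\]
which is essentially supported on the simplex $\{s_i\ge0\}$ of volume $L^{n-1}/(n-1)!$. We apply the method of cumulants, in the form developed by Bj\"orklund and Gorodnik \cite{BG}. There are two obstacles.

The first is that the simplex meets all Weyl chambers. For a root $\alpha(s)=s_i-s_j$, put $u_\alpha(k):=1+kE_{ji}$, so that
\begin{equation}\label{eq:comm}
u_\alpha(k)\,a(s)=a(s)\,u_\alpha\big(ke^{-\alpha(s)}\big).
\end{equation}
Replacing $g$ by $gu_\alpha(1)$ is thus a small perturbation where $\alpha$ is large and positive. On that side we can separate the values of the field by unipotent averaging, as in Bj\"orklund, Einsiedler and Gorodnik \cite{BEG}. On the other side the same step is enormous. We separate the two sides using expansion in the finite quotients of $\SL_2(\bZ)$, the tool which controls modular inversion in \cite{Shk,KL}. An induction that alternates between the two arguments gives decorrelation of all orders (Theorem \ref{th:multi}). This takes up Sections \ref{s:equi}--\ref{s:corr}.

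The second obstacle is the boundary of the simplex, where the points $ga(s)$ do not equidistribute. A layer of unit width already has volume of order $L^{n-2}\ge L^{(n-1)/2}$, so it cannot be bounded trivially. Bj\"orklund, Fregoli and Gorodnik \cite{BFG} control such a layer for horospherical measures by a decorrelation estimate that involves only mutual distances. We prove an estimate of this kind for our discrete measures in Section \ref{s:bd}, using the cuspidality of $\phi$.

Sections \ref{s:int} and \ref{s:cum} treat the variance and the cumulants of the interior part. In Section \ref{s:const} we show that $\sigma_\phi>0$ for Maass forms and compute $\sigma_\phi$ for harmonic $2$-forms. In Section \ref{s:end} we pass to primitive columns.

\section{Tessellating the flat}

We fix $n\ge3$, the form $\phi$, and an integer $N$ such that $\Gamma$ contains the principal congruence subgroup of level $N$. Implied constants and the positive constants $c,C,\eta$ may depend on these data, and $D$ is assumed large. The symbols $\bE$, $\bP$ and $\|\cdot\|_2$ refer to the uniform measure on $\Gamma\backslash\cM_D$. We write $|\cdot|$ for the maximum norm, and $P(B):=\int_BF_s\,ds$ for $B\subset\fa_L$.

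Vectors are rows. For a lattice $\Lambda$, let $\lambda_1(\Lambda)$ be the least norm of a non-zero vector, and put $\lambda_1(\Gamma h):=\lambda_1(\bZ^nh)$. If $\Lambda\subset\bR^k$ is unimodular and $k\ge2$, then Minkowski's theorem in the hyperplane orthogonal to a shortest dual vector gives
\begin{equation}\label{eq:mink}
\lambda_1(\Lambda)\ll\lambda_1(\Lambda^*)^{1/(k-1)}.
\end{equation}

We use the scales
\[
\ell:=L^{1/(2n(n+1))},\qquad \rho_m:=\ell^{m+1}\quad(1\le m\le n).
\]
Note that $\rho_n^n=L^{1/2}$ and that $e^{-\ell}$ decays faster than any power of $L$. We divide $\fa_L$ into four parts:
\begin{align*}
\Sigma^{\rm out}&:=\{\min s_i<-\rho_1\},&
\Sigma^{\rm cen}&:=\{\min s_i>\rho_1,\ \max s_i-\min s_i\le\rho_1\},\\
\Sigma^{\rm bd}&:=\{|\min s_i|\le\rho_1\},&
\Sigma&:=\{\min s_i>\rho_1,\ \max s_i-\min s_i>\rho_1\}.
\end{align*}
The main contribution will come from
\[
\Sigma_\eps:=\{s\in\Sigma:\ |s_i-s_j|\ge\eps L\text{ for all }i\ne j\},\qquad\eps>0.
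\]
For a set $J\subset\{1,\dots,n\}$ of cardinality $m\in[1,n-1]$, we also put
\[
B_J:=\{s\in\fa_L:\ -\rho_1\le s_j\le\rho_m\text{ for }j\in J,\ \ s_i>\rho_{m+1}\text{ for }i\notin J\}.
\]

\begin{lem}\label{l:tess}
We have $|P(\Sigma^{\rm out})|+|P(\Sigma^{\rm cen})|\ll L^{1/2}$. The sets $B_J$ cover $\Sigma^{\rm bd}$, and $\Vol(B_J)\ll\rho_nL^{n-2}$.
\end{lem}

\begin{proof}
The dual of $\bZ^nga(s)$ contains $e^{s_j}e_j$ for each $j$. Cusp forms decay faster than any power of $\lambda_1$, so \eqref{eq:mink} gives $|F_s|\ll e^{\min s_j}$. Hence
\[
|P(\Sigma^{\rm out})|\ll\int_{\rho_1}^\infty(L+y)^{n-2}e^{-y}\,dy\ll1.
\]
Also $\Vol(\Sigma^{\rm cen})\ll\rho_1^{n-1}\le L^{1/2}$.

Given $s\in\Sigma^{\rm bd}$, take the largest $m$ such that the $m$-th smallest coordinate is at most $\rho_m$. Then $1\le m<n$, because $\max s_i\ge L/n>\rho_n$. So $s\in B_J$, where $J$ indexes the $m$ smallest coordinates. The volume bound is clear.
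\end{proof}

\section{Equidistribution at a single point}\label{s:equi}

\subsection{Non-divergence}
Let $\cN_k(D)$ be the number of sublattices of index $D$ in $\bZ^k$. Exactly $d^{k-1}\cN_{k-1}(D/d)$ of them meet $\bR e_1$ in $d\bZ e_1$. Summing over $d\mid D$ and using induction, we get
\begin{equation}\label{eq:count}
\cN_1(D)=1,\qquad \cN_k(D)\asymp D^{k-1}\sum_{d\mid D}d^{-1}\quad(k\ge2).
\end{equation}
Note that $\bZ^ng$ is uniformly distributed among the sublattices of index $D$.

\begin{lem}\label{l:nondiv}
Let $2\le k\le n$ and $D'\mid D$, and let $s\in\bR^k$ have non-negative coordinates with sum $\ln D'$. For $y>0$, the proportion of sublattices $\Lambda\subset\bZ^k$ of index $D'$ with $\lambda_1(\Lambda a(s))\le e^{-y}$ is $O(L^Ce^{-y/\ln L})$.
\end{lem}

\begin{proof}
For such a lattice there are a primitive $w\in\bZ^k$ and $d\mid D'$ with
\[
\Lambda\cap\bR w=d\bZ w,\qquad |w_i|\le e^{s_i-y}/d\quad(1\le i\le k).
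\]
Since $\SL_k(\bZ)$ is transitive on primitive vectors, \eqref{eq:count} shows that the first condition has probability $O(d/D')$ for given $w$ and $d$. The second allows $O(e^{-2y}D'/d^2)$ vectors with at least two non-zero coordinates. It allows $w=\pm e_i$ only if $D'/d\ge e^y$. With $\theta:=1/\ln L$, the proportion is therefore
\[
\ll e^{-2y}\sum_{d\mid D'}d^{-1}+\sum_{d\mid D',\,d\ge e^y}d^{-1}
\ll e^{-\theta y}\prod_{p\mid D}(1-p^{\theta-1})^{-1}.
\]
As $D$ has at most $2L$ prime factors, the logarithm of the product is $\ll\sum_{j\le2L}j^{\theta-1}\ll\ln L$.
\end{proof}

\subsection{Expanding translates}
For a smooth real function $\psi$ on $X$ with bounded derivatives, let $\|\psi\|$ be the supremum of its left-invariant derivatives of order at most a fixed large integer. Put $(h\cdot\psi)(x):=\psi(xh)$. Then $\|\psi\psi'\|\ll\|\psi\|\|\psi'\|$ and $\|h\cdot\psi\|\ll\|h\|^C\|\psi\|$, and $\psi$ has Lipschitz constant $O(\|\psi\|)$. We use exponential mixing (see \cite[\S2.4]{KM1}): for some $\eta_0\in(0,1)$,
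\begin{equation}\label{eq:mix}
\big|\langle h\cdot\psi,\psi'\rangle_{L^2(\mu)}-\mu(\psi)\mu(\psi')\big|\ll\|h\|^{-\eta_0}\|\psi\|\|\psi'\|.
\end{equation}
Since $\mu(\phi)=0$, this shows that the integral defining $\sigma_\phi^2$ converges.

Given a partition $\{1,\dots,n\}=I\sqcup J$ into non-empty sets, put
\[
u(Y):=1+\sum_{j\in J,\,i\in I}Y_{ji}E_{ji},\qquad Y\in\bR^{J\times I}.
\]
These matrices form the unipotent radical $U$ of a maximal parabolic subgroup. Let $\varpi\in\fa_0$ have coordinates $|J|/n$ on $I$ and $-|I|/n$ on $J$. Then $b_y:=a(-y\varpi)$ satisfies $b_y^{-1}u(Y)b_y=u(e^yY)$. The next lemma is Margulis' thickening argument (compare \cite[Theorem 2.3]{KM2}).

\begin{lem}\label{l:thick}
For $x\in X$ and $y\ge0$,
\[
\Big|\int_{[0,1]^{J\times I}}\psi(xu(Y)b_y)\,dY-\mu(\psi)\Big|\ll\lambda_1(x)^{-C}e^{-\eta y}\|\psi\|.
\]
\end{lem}

\begin{proof}
Let $Q$ be the parabolic subgroup opposite to $U$, and let $\vartheta>0$ be small. Take a probability density $\chi(u(Y)p)=\chi_1(Y)\chi_2(p)$ on $\SL_n(\bR)$, where $\chi_1$ is the indicator of the cube mollified at scale $\vartheta$, and $\chi_2$ is a bump function of radius $\vartheta$ on $Q$. Let $\Theta$ be the density of its image under $h\mapsto xh$. On a fixed compact set this map has fibres of size $O(\lambda_1(x)^{-C})$, so $\|\Theta\|\ll(\vartheta\lambda_1(x))^{-C}$.

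The map $p\mapsto b_y^{-1}pb_y$ does not expand $Q$. Hence the integral equals $\langle b_y\cdot\psi,\Theta\rangle+O(\vartheta\|\psi\|)$. Now apply \eqref{eq:mix}, taking for $\vartheta$ a small power of $e^{-y}$.
\end{proof}

\begin{prop}\label{p:one}
For $s\in\Sigma$, we have $|\bE\,\psi(ga(s))-\mu(\psi)|\ll e^{-\ell}\|\psi\|$.
\end{prop}

\begin{proof}
Put $y:=\rho_1=\ell^2$. Since $s\in\Sigma$, there is a partition with $s_i-s_j\ge y/n$ for $i\in I$ and $j\in J$, and $s':=s+y\varpi$ has non-negative coordinates. For every $Y$,
\[
a(s')u(Y)b_y=u(\widetilde Y)a(s)=u(Z)\,a(s)\,u\big(O(e^{-y/n})\big),
\]
where $\widetilde Y_{ji}=e^{s_i'-s_j'}Y_{ji}$ and $Z$ is the integer part of $\widetilde Y$. As $gu(Z)$ has the same law as $g$,
\[
\bE\,\psi(ga(s))=\bE\int_{[0,1]^{J\times I}}\psi\big(ga(s')u(Y)b_y\big)\,dY+O(e^{-y/n}\|\psi\|).
\]
If $\lambda_1(\Gamma ga(s'))>e^{-cy}$ with $c$ small, then Lemma \ref{l:thick} evaluates the integral with error $O(e^{-\eta y/2}\|\psi\|)$. By Lemma \ref{l:nondiv}, the opposite event has probability $\ll L^Ce^{-c\ell^2/\ln L}\ll e^{-\ell}$.
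\end{proof}

\section{Expansion in finite quotients}

Write $G_q:=\SL_2(\bZ/q\bZ)$. We call a $2\times2$ matrix over $\bZ/q\bZ$ \emph{primitive} if it is non-zero modulo every prime factor of $q$.

\begin{theorem}[{\cite[Theorem 2.4]{Zh}; for square-free $q$, \cite[Proposition 4.2]{BGS}}]\label{th:flat}
For $\gamma,\kappa>0$ there are $\beta,\delta_0>0$ such that the following holds for all large $q$. Let $\nu$ be a probability measure on $G_q$ with $\|\nu\|_{\ell^2}>q^{-3/2+\gamma}$. Suppose that
\begin{equation}\label{eq:nonconc}
\nu\{x:\ \tr(Bx)\equiv b\bmod d\}<d^{-\kappa}
\end{equation}
for all primitive $B$, all $b$, and all $d\mid q$ with $d>q^\beta$. Then $\|\nu*\nu\|_{\ell^2}<q^{-\delta_0}\|\nu\|_{\ell^2}$.
\end{theorem}

An irreducible representation of $G_q$ has \emph{level} $q$ if it does not factor through $G_d$ for any proper divisor $d$. Let $u_\pm(k)$ be the upper and lower unipotent matrices with entry $k$. We need the following consequence of Theorem \ref{th:flat}. The deduction is the method of Bourgain and Gamburd \cite{BoG}, and our verification of \eqref{eq:nonconc} follows \cite[\S3.1]{KL}.

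\begin{prop}\label{p:exp}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $\pi$ be an irreducible unitary representation of level $q$, let $\gcd(M,q)=1$, and let $H\ge q^\eps$ be an integer. Let $\mathsf A_\pm$ be the average of $\pi(u_\pm(Mk))$ over $|k|\le H$. Then $\|\mathsf A_-\mathsf A_+\|\ll_\eps q^{-\delta}$.
\end{prop}

\begin{proof}
We may assume that $q$ is large. Let $\nu$ be the law of
\[
x=u_+(Mk_1)\,u_-(Mk_2+Mk_4)\,u_+(Mk_3),
\]
where the $k_i$ are independent and uniform in $\bZ\cap[-H,H]$. Then $\pi(\nu)=(\mathsf A_-\mathsf A_+)^*(\mathsf A_-\mathsf A_+)$.

Suppose that $f$ is a multilinear polynomial in $j$ of the $k_i$, and that the coefficient of their product is prime to $m$. With $\mathsf d$ the divisor function, we claim that
\begin{equation}\label{eq:multil}
\Pr(m\mid f)\le j/H+\mathsf d(m)^{j-1}/m.
\end{equation}
This is clear for $j=1$. In general, write $f=kf_1+f_0$, where $k$ is one of the variables. Counting solutions in $k$ gives
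\[
\Pr(m\mid f)\le\frac1H+\frac1m\sum_{m'\mid m}\varphi(m')\Pr(m'\mid f_1),
\]
since the sum is the mean of $\gcd(f_1,m)$. So \eqref{eq:multil} follows by induction.

Now fix $k_4$. Then $\tr(Bx)-b$ is multilinear in $k_1,k_2,k_3$. Up to units, the coefficients of $k_2$, $k_1k_2$, $k_2k_3$, $k_1k_2k_3$ are the entries of $B$. For each prime $p\mid d$, choose a maximal monomial among those of the four whose coefficient is prime to $p$. The same monomial is chosen for all prime factors of some divisor $m\ge d^{1/4}$ of $d$. We freeze the variables absent from it and apply \eqref{eq:multil}. This bounds the left side of \eqref{eq:nonconc} by $3/H+\mathsf d(d)^2d^{-1/4}$. Thus \eqref{eq:nonconc} holds with $\kappa=\min(\eps/2,1/8)$.

The condition passes to convolution powers. Iterating Theorem \ref{th:flat} with $\gamma=1/8$, we find $k=k(\eps)$ with $\|\nu^{*k}\|_{\ell^2}^2\le q^{-3+1/4}$.

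It remains to bound $\dim\pi$ from below. We have $\pi=\bigotimes\pi_p$, where $\pi_p$ has level $p^j\,\|\,q$. The kernel of $G_{p^j}\to G_{p^{j-1}}$ is normally generated by $u_+(p^{j-1})$. Hence $\pi_p(u_+(1))$ has an eigenvalue of order $p^j$, and conjugation by diagonal matrices produces at least $\varphi(p^j)/4$ distinct eigenvalues. So $\dim\pi\gg q^{1/2}$, and the Plancherel formula gives
\[
\|\mathsf A_-\mathsf A_+\|^{4k}=\|\pi(\nu^{*k})\|^2\le\frac{|G_q|}{\dim\pi}\,\|\nu^{*k}\|^2_{\ell^2}\ll q^{-1/4}.\qedhere
\]
\end{proof}

\section{Correlations along the flat}\label{s:corr}

We call points $s^1,\dots,s^r\in\fa_L$ \emph{$\delta$-independent} if, for all $\psi_1,\dots,\psi_r$,
\[
\Big|\bE\prod_{l=1}^r\psi_l(ga(s^l))-\prod_{l=1}^r\mu(\psi_l)\Big|\le\delta\prod_{l=1}^r\|\psi_l\|.
\]
The goal of this section is the following result.

\begin{theorem}\label{th:multi}
For $r\in\bN$ and $\eps>0$ there is $\eta_r=\eta_r(\eps)>0$ such that, for $0\le R\le\ell$, any $r$ points of $\Sigma_\eps$ with mutual distances at least $R$ are $O_{r,\eps}(e^{-\eta_rR})$-independent.
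\end{theorem}

We start with points that lie on one side of a wall.

\begin{lem}\label{l:avg}
Let $\alpha$ be a root, $d\in\bN$ and $y>0$. Suppose that $\ln d\le\alpha(s^1)\le\alpha(s^l)$ for $l=1,\dots,r$, and that the points indexed by
\[
T:=\{l:\ \alpha(s^l)<\alpha(s^1)+2y\}
\]
are $\delta$-independent. Let $F(g)=\prod_l\psi_l(ga(s^l))$, where $\|\psi_l\|\le1$ and $\mu(\psi_1)=0$. Then the orthogonal projection of $F$ onto the right $u_\alpha(d)$-invariant functions on $\Gamma\backslash\cM_D$ has norm
\[
\ll_r e^{-\eta_0y/2}+e^{C_ry}\delta^{1/2}.
\]
\end{lem}

\begin{proof}
Put $h_l:=de^{-\alpha(s^l)}\le1$ and $H:=\lceil e^y/h_1\rceil$, so that $e^y\le Hh_1\le2e^y$. The norm in question is at most that of $H^{-1}\sum_{k=1}^HF(gu_\alpha(dk))$. By \eqref{eq:comm}, the translation by $u_\alpha(dk)$ replaces $\psi_l$ with $\psi_{l,k}:=u_\alpha(kh_l)\cdot\psi_l$.

For $l\notin T$ we have $kh_l\le2e^{-y}$. These factors may be taken out of the average at a cost of $O_r(e^{-y})$, and then bounded by $1$. For $l\in T$ we have $\|\psi_{l,k}\|\ll e^{Cy}$. So the remaining average has squared norm
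\[
H^{-2}\sum_{k,k'=1}^H\ \prod_{l\in T}\mu(\psi_{l,k}\psi_{l,k'})+O_r(e^{2C_ry}\delta).
\]
By \eqref{eq:mix}, the factor $l=1$ is $\ll(1+|k-k'|h_1)^{-\eta_0}$, and the others are at most $1$. The first term is therefore $\ll H^{-1}+(Hh_1)^{-\eta_0}\ll e^{-\eta_0y}$.
\end{proof}

Since the coordinates of $s-s'$ sum to zero, any $s,s'\in\fa_L$ admit a root $\alpha$ with
\begin{equation}\label{eq:root}
|\alpha(s)-\alpha(s')|\ge|s-s'|.
\end{equation}
By a \emph{chamber} we mean one of the $n!$ closed sets on which the coordinates have a given order.

\begin{cor}\label{c:two}
If $s,s'\in\Sigma$ lie in the same chamber, then $\bE F_sF_{s'}\ll e^{-\eta\min(|s-s'|,\ell)}$.
\end{cor}

\begin{proof}
Take $\alpha$ as in \eqref{eq:root}. Changing its sign and exchanging the points if needed, we have $0\le\alpha(s)\le\alpha(s')$. Apply Lemma \ref{l:avg} with $d=1$ and $y=c\min(|s-s'|,\ell)$, where $c$ is small. Then $T=\{1\}$, and $\delta\ll e^{-\ell}$ by Proposition \ref{p:one}. The norm of the projection bounds the mean.
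\end{proof}

\begin{proof}[Proof of Theorem \ref{th:multi}]
The case $r=1$ is Proposition \ref{p:one}. Let $r\ge2$, and assume the result for all smaller families, with exponent $\eta_{r-1}$. We write each $\psi_l$ as a constant plus a function of mean zero and expand the product. It then suffices to bound $\bE F$, where
\[
F(g)=\prod_{l=1}^r\psi_l(ga(s^l)),\qquad \|\psi_l\|\le1,\quad\mu(\psi_l)=0.
\]
By \eqref{eq:root}, there is a root $\alpha$ whose values at two of the points differ by at least $R$. Put $y:=cR$, where $c\le1/2$ is so small that $C_rc\le\eta_{r-1}/4$. Whenever $|T|<r$, the bound of Lemma \ref{l:avg} is then $O(e^{-\eta'R})$ for some $\eta'\in(0,1)$.

Suppose first that all the $\alpha(s^l)$ have the same sign, say positive. We relabel so that $\alpha(s^1)$ is least. Since $2y\le R$, we have $|T|<r$. Lemma \ref{l:avg} with $d=1$ gives $\bE F\ll e^{-\eta'R}$.

Now suppose that both signs occur. Write $F=F^+F^-$, where $F^\pm$ collects the factors with $\pm\alpha(s^l)\ge\eps L$. Let $M$ be the powerful part of $ND$ if this is at most $e^\ell$, and let $M=1$ otherwise. Thus $ND=MD_1$ with $\gcd(M,D_1)=1$.

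The matrices $u_{\pm\alpha}(1)$ generate a copy of $\SL_2(\bZ)$. Let $\Delta$ be its principal congruence subgroup of level $M$, acting on $V:=L^2(\Gamma\backslash\cM_D)$ by right translation. If $\gamma\equiv1\bmod ND$, then $g\gamma g^{-1}\equiv1\bmod N$, because $Dg^{-1}$ is integral. So $\Delta$ acts through its quotient $G_{D_1}$. We obtain an orthogonal decomposition
\[
V=\bigoplus_{q\mid D_1}V_q,
\]
where $V_q$ is the sum of the irreducible subrepresentations of level $q$. Put $q_0:=e^{\eta'R/2}$.

\emph{Small levels.} The space $V_q$ is fixed by $u_\alpha(Mq)$. For $q\le q_0$ we have $\ln(Mq)\le2\ell\le\eps L$, and $F^+$ has fewer than $r$ factors. By Lemma \ref{l:avg} with $d=Mq$, the component of $F^+$ in $V_q$ has norm $O(e^{-\eta'R})$. Together these levels contribute $O(e^{-\eta'R/2})$ to $\bE F=\langle F^+,F^-\rangle$.

\emph{Large levels.} Let $\Pi$ be the projection onto $\bigoplus_{q>q_0}V_q$. Let $\mathsf A_\pm$ be the average of the translations by $u_{\pm\alpha}(Mk)$ over $|k|\le H:=\lfloor D^{\eps/2}\rfloor$. These operators are self-adjoint and commute with $\Pi$. By \eqref{eq:comm},
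\[
\|\mathsf A_\pm F^\pm-F^\pm\|_2\ll MHD^{-\eps}\ll e^{-\ell}.
\]
Since $H\ge q^{\eps/3}$ for all $q\mid D_1$, Proposition \ref{p:exp} gives
\[
\langle\Pi F^+,\Pi F^-\rangle=\langle\mathsf A_-\mathsf A_+\Pi F^+,\Pi F^-\rangle+O(e^{-\ell})\ll q_0^{-\delta}+e^{-\ell}.
\]
This closes the induction.
\end{proof}

\begin{rmk}\label{r:sqfree}
Proposition \ref{p:exp} is used nowhere else. If the powerful part of $ND$ is at most $e^\ell$, then only square-free levels occur above. This condition holds for all large square-free $D$, and for a set of $D$ of density one.
\end{rmk}

\section{Estimating the variance: the boundary}\label{s:bd}

On $B_J$ there is no equidistribution, but distant values of the field are still almost orthogonal.

\begin{prop}\label{p:bd}
Let $|J|=m$. If $s,s'\in B_J$ and $|s-s'|\ge\rho_{m+1}$, then $\bE F_sF_{s'}\ll e^{-\ell}$.
\end{prop}

\begin{proof}
Let $I$ be the complement of $J$, and put $\rho:=\rho_{m+1}=\ell\rho_m$. The coordinates in $J$ differ by at most $2\rho_m$. So $|I|\ge2$, and $|s_i-s_i'|\ge\rho$ for some $i\in I$. It follows that
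\begin{equation}\label{eq:max}
\sum_{i\in I}\max(s_i,s_i')=\frac12\sum_{i\in I}\big(s_i+s_i'+|s_i-s_i'|\big)\ge L-n\rho_m+\rho/2.
\end{equation}

For $g\in\cM_D$, put $\Lambda_g:=\bZ^ng\cap\bR^I$ and
\[
f(Y):=F_s(gu(Y)),\qquad f'(Y):=F_{s'}(gu(Y)),\qquad Y\in\bR^{J\times I}.
\]
If the rows of $Y$ lie in $N\Lambda_g$, then so do the rows of $gu(Y)-g$, and hence $gu(Y)g^{-1}\in\Gamma$. Thus $f$ and $f'$ are periodic, and their frequencies $\xi$ are matrices with rows in $N^{-1}\Lambda_g^*$. Their constant terms vanish, because $\phi$ is cuspidal and $gUg^{-1}$ is the unipotent radical of a rational parabolic subgroup. By \eqref{eq:comm},
\begin{equation}\label{eq:der}
\partial f/\partial Y_{ji}\ll e^{\rho_m-s_i}\le e^{-\ell},
\end{equation}
and similarly for $f'$.

The law of $g$ is invariant under $u(Y)$ for integral $Y$. We average over integral $Y$ modulo $ND$, and then use \eqref{eq:der} to pass to real $Y$. This gives
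\[
\bE F_sF_{s'}=\bE\sum_{\xi\ne0}\widehat f(\xi)\,\overline{\widehat{f'}(\xi)}+O(e^{-\ell}).
\]
By \eqref{eq:der} and Parseval's identity, the frequencies with $|\xi_{ji}|>e^{2\rho_m-s_i}$ for some $j,i$ contribute $O(e^{-2\rho_m})$ to $\sum|\widehat f(\xi)|^2$. The same holds for $f'$ with $s'$ in place of $s$. The sum over $\xi$, which is always bounded, is therefore $O(e^{-\ell})$ unless there is a non-zero $\zeta\in\Lambda_g^*$ with
\begin{equation}\label{eq:zeta}
|\zeta_i|\le Ne^{2\rho_m-\max(s_i,s_i')}\qquad(i\in I).
\end{equation}

To bound the probability of \eqref{eq:zeta}, we condition on the index $D'$ of $\Lambda_g$ in $\bZ^I$, which divides $D$. Every sublattice of index $D'$ arises from exactly $(D')^m\cN_m(D/D')$ lattices $\bZ^ng$. So $\Lambda_g$ is conditionally uniform.

Put $z_i:=\max(s_i,s_i')-\rho/(4n)$. Then $z_i\ge0$, and $\sum_Iz_i\ge L$ by \eqref{eq:max}. Hence there is $s''\in\bR^I$, depending on $g$ only through $D'$, with $0\le s_i''\le z_i$ and $\sum_Is_i''=\ln D'$. If \eqref{eq:zeta} holds, then the dual of the unimodular lattice $\Lambda_ga(s'')$ contains a non-zero vector of norm at most $e^{-\rho/(5n)}$. By \eqref{eq:mink}, we then have $\lambda_1(\Lambda_ga(s''))\le e^{-c\rho}$. By Lemma~\ref{l:nondiv}, this has conditional probability $\ll L^Ce^{-c\rho/\ln L}\ll e^{-\ell}$.
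\end{proof}

\begin{cor}\label{c:bd}
We have $\|P_\phi-P(\Sigma)\|_2^2\ll L^{n-3/2}$.
\end{cor}

\begin{proof}
For a measurable set $B\subset B_J$, Proposition \ref{p:bd} gives
\[
\|P(B)\|_2^2\ll\Vol(B_J)\rho_n^{n-1}+L^{2n}e^{-\ell}\ll L^{n-3/2}.
\]
Now apply Lemma \ref{l:tess} and the triangle inequality.
\end{proof}

\section{Estimating the variance: the interior}\label{s:int}

Let $v_\eps$ be the volume of $\{s\in\fa_1:\ s_i\ge0,\ |s_i-s_j|\ge\eps\text{ for }i\ne j\}$. Then $v_\eps\to1/(n-1)!$ as $\eps\to0$.

\begin{prop}\label{p:var}
For fixed $\eps>0$, as $D\to\infty$,
\[
\bE P(\Sigma_\eps)\to0\qquad\text{and}\qquad L^{1-n}\,\bE P(\Sigma_\eps)^2\to v_\eps\sigma_\phi^2.
\]
Moreover, with an implied constant independent of $\eps$,
\[
\limsup_{D\to\infty}L^{1-n}\|P_\phi-P(\Sigma_\eps)\|_2^2\ll\eps.
\]
\end{prop}

\begin{proof}
The first claim follows from Proposition \ref{p:one}. Next,
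\[
\bE P(\Sigma_\eps)^2=\int_{\fa_0}\int_{\Sigma_\eps\cap(\Sigma_\eps-t)}\bE F_sF_{s+t}\,ds\,dt.
\]
By Theorem \ref{th:multi}, the integrand is $O_\eps(e^{-\eta_2\min(|t|,\ell)})$. So the range $|t|>\ell$ contributes $o(1)$, and dominated convergence applies to the rest after division by $L^{n-1}$. For fixed $t$, the inner domain has volume $(v_\eps+o(1))L^{n-1}$. By Proposition \ref{p:one} applied to $\phi\,(a(t)\cdot\phi)$, the integrand tends to $\langle a(t)\cdot\phi,\phi\rangle$ uniformly in $s$. This proves the second claim.

Finally, $\Vol(\Sigma\setminus\Sigma_\eps)\ll\eps L^{n-1}$. If $B$ is the part of this set in one chamber, then Corollary \ref{c:two} gives $\|P(B)\|_2^2\ll\eps L^{n-1}+L^{2n}e^{-\ell}$. Together with Corollary \ref{c:bd}, this proves the last claim.
\end{proof}

\section{Estimating the higher cumulants}\label{s:cum}

The joint cumulant of bounded random variables $Z_1,\dots,Z_r$ is
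\[
\Cum(Z_1,\dots,Z_r):=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{I\in\mathcal P}\bE\prod_{l\in I}Z_l,
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,r\}$. It is multilinear, and it vanishes if the variables split into two non-empty independent families. We write $\Cum_r(Z)$ when all the variables equal $Z$.

\begin{prop}\label{p:cum}
For fixed $\eps>0$ and $r\ge3$, we have $\Cum_r(P(\Sigma_\eps))=o(L^{r(n-1)/2})$.
\end{prop}

\begin{proof}
We use the clustering argument of \cite{BG}, with constants depending on $r$ and $\eps$. Suppose that $\{s^1,\dots,s^r\}\subset\Sigma_\eps$ has diameter at least $\ell$. Put $R_j:=C_0^{\,j-r}\ell/r$ for $0\le j\le r$, where $C_0$ is a large constant. Let $\cQ_j$ be the partition into the components of the graph that joins points at distance at most $R_j$.

These partitions become coarser as $j$ grows, and $\cQ_r$ has at least two blocks. So $\cQ_j=\cQ_{j+1}$ for some $j<r$. The blocks of this partition have diameters at most $rR_j$ and mutual distances at least $C_0R_j$.

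Choose a point $s^B$ in each block $B$. For $I\subset\{1,\dots,r\}$, put
\[
\psi_{I,B}:=\prod_{l\in I\cap B}a(s^l-s^B)\cdot\phi .
\]
Then $\prod_B\|\psi_{I,B}\|\ll e^{CR_j}$, with $C$ independent of $C_0$. If $C_0$ is large enough, Theorem \ref{th:multi} gives
\[
\bE\prod_{l\in I}F_{s^l}=\prod_B\mu(\psi_{I,B})+O(e^{-R_0}).
\]
The main terms are the mixed moments of the variables $\phi(x_Ba(s^l-s^B))$, $l\in B$, where the $x_B$ are independent with law $\mu$. Their joint cumulant is zero. Hence $\Cum(F_{s^1},\dots,F_{s^r})\ll e^{-c\ell}$.

We bound the tuples of diameter less than $\ell$ trivially and integrate. This yields
\[
\Cum_r(P(\Sigma_\eps))\ll(L\,\ell^{\,r-1})^{n-1}.
\]
Since $\ell\le L^{1/24}$ and $r\ge3$, we have $L\,\ell^{\,r-1}=o(L^{r/2})$.
\end{proof}

\section{Computing the limiting variance}\label{s:const}

\subsection{Maass forms}

\begin{prop}\label{p:maass}
If $\phi\ne0$ is right $\SO(n)$-invariant, then $\sigma_\phi>0$.
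\end{prop}

\begin{proof}
Let $\pi$ be an irreducible unitary generic spherical representation of $\PGL_k(\bR)$, $k\ge2$. Let $c(\pi)$ be the integral of its spherical function over the positive diagonal subgroup $A_k$ of $\SL_k(\bR)$. Cuspidal representations are generic \cite{Sha}. Decomposing $\phi$ into irreducible components, we see that $\sigma_\phi^2$ is a positive combination of numbers $c(\pi)$ with $k=n$. We prove that $c(\pi)>0$ by induction on $k$.

Let $W$ be the spherical Whittaker function of $\pi$, restricted to $\GL_{k-1}(\bR)$. Let $U'$ be the upper unipotent subgroup of $\GL_{k-1}(\bR)$. We use two known facts.
\begin{enumerate}
\item[(a)] The invariant inner product on the Whittaker model is given by integration over $U'\backslash\GL_{k-1}(\bR)$, and $|W|^2|\det|^t$ is integrable there for all $t$ near $0$ \cite{JS,Bar}.
\item[(b)] Let $W'$ be the spherical Whittaker function, for the opposite character, of a tempered spherical representation $\pi'$ of $\PGL_{k-1}(\bR)$. Then $WW'$ is integrable on $U'\backslash\GL_{k-1}(\bR)$. Its integral is a non-zero multiple of $L(1/2,\pi\times\pi')$, which is a product of Gamma values and so is non-zero \cite{St}.
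\end{enumerate}
All functions involved are right invariant under diagonal sign matrices, so we may restrict to positive determinants. Put
\[
W_0(h):=\int_0^\infty W(zh)\,\frac{dz}z,\qquad h\in\SL_{k-1}(\bR).
\]
By (a) and the Cauchy--Schwarz inequality, this integral converges absolutely in the space $\mathcal V$ of square-integrable Whittaker functions on $U'\backslash\SL_{k-1}(\bR)$. By (b), $W_0\ne0$. Modulo scalars, $A_k$ is the product of $A_{k-1}$ and the group of the $z$'s. So (a) gives
\[
c(\pi)=C\int_{A_{k-1}}\langle a\cdot W_0,W_0\rangle_{\mathcal V}\,da,\qquad C>0.
\]
For $k=2$, this equals $C|W_0|^2>0$.

For $k>2$, the representation $\mathcal V$ is tempered, because $U'$ is amenable, and $W_0$ is a spherical vector in it. The integrand is therefore the integral of tempered spherical functions against a non-zero finite positive measure $m$. These functions are dominated by Harish-Chandra's function $\Xi$, which is integrable on $A_{k-1}$. Tempered spherical representations are generic, so $c(\pi)=C\int c(\pi')\,dm(\pi')>0$.
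\end{proof}

\subsection{Harmonic forms}
Let $n=3$. We regard the form $\omega$ of Theorem \ref{th:1} as an $\SO(3)$-equivariant map from $\bigwedge^2\fp$ to the cusp forms on $X$. Put
\begin{equation}\label{eq:phi}
\phi:=\omega(\mathsf h),\qquad \mathsf h:=\diag(1,0,-1)\wedge\diag(0,1,-1).
\end{equation}
Then $\int_{[g]}\omega=P_\phi(g)$ and $|\mathsf h|^2=3$.

\begin{prop}\label{p:harm}
For the form \eqref{eq:phi}, we have $\sigma_\phi^2=\frac32\|\omega\|^2$.
\end{prop}

\begin{proof}
\emph{The representation.} Let $\mathcal D$ be the holomorphic discrete series of $\SL_2(\bR)$ of weight $3$. Its reproducing vectors $e_\tau$, $\operatorname{Im}\tau>0$, can be normalized so that
\begin{equation}\label{eq:kernel}
m\cdot e_i=\overline{j(m,i)}^{\,-3}e_{mi},\qquad
\langle e_{\tau'},e_\tau\rangle=\int_0^\infty4\xi^2e^{i\xi(\tau-\overline{\tau'})}\,d\xi,
\end{equation}
where $j$ is the usual automorphy factor. In particular, $\|e_\tau\|^2=(\operatorname{Im}\tau)^{-3}$.

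Apart from the trivial one, $\SL_3(\bR)$ has exactly one irreducible unitary representation $\pi_0$ with non-zero relative Lie algebra cohomology \cite{Sp}. It is realized on the functions $f:\SL_3(\bR)\to\mathcal D$ with
\[
f(ph)=\lambda^{-3}\,m\cdot f(h),\qquad
p=\begin{pmatrix}\lambda m&0\\ *&\lambda^{-2}\end{pmatrix},\quad m\in\SL_2(\bR),\ \lambda>0,
\]
and its squared norm is the integral of $\|f\|^2$ over the sphere of oriented planes. By Kuga's lemma \cite[Ch.~II]{BW}, the values of $\omega$ lie in the $\pi_0$-isotypic subspace of $L^2(X)$.

We have $\bigwedge^2\fp=\mathcal H_1\oplus\mathcal H_3$, where $\mathcal H_l$ denotes the harmonic polynomials of degree $l$. By Frobenius reciprocity, $\pi_0$ does not contain $\mathcal H_1$ and contains $\mathcal H_3$ once. The embedding is
\[
f_v(k)=v\big((1,i,0)k\big)\,e_i,\qquad k\in\SO(3).
\]
The vector $\mathsf h$ is fixed by the diagonal sign matrices, so it is a multiple of $v=x_1x_2x_3$. Write $f:=f_v$. Since $\dim\mathcal H_3=7$, Schur's lemma gives $\mu(\phi^2)=\frac37\|\omega\|^2$. Hence
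\begin{equation}\label{eq:c0}
\sigma_\phi^2=\tfrac37\,c_0\|\omega\|^2,\qquad
c_0:=\|f\|^{-2}\int_{\fa_0}\langle\pi_0(a(t))f,f\rangle\,dt .
\end{equation}

The group $A_3$ acts simply transitively on each of the eight open octants of the sphere. The signed permutation matrices in $\SO(3)$ permute the octants transitively, normalize $A_3$, and fix $f$ up to sign. So we may compute on a single octant:
\begin{equation}\label{eq:ratio}
c_0=\frac{\big\|\int_{\fa_0}f(h_0a(t))\,dt\big\|^2}{\int_{\fa_0}\|f(h_0a(t))\|^2\,dt},\qquad
h_0:=\begin{pmatrix}1&0&-1\\0&1&-1\\0&0&1\end{pmatrix}.
\end{equation}
Absolute convergence will follow from \eqref{eq:fnorm}.

\emph{Coordinates.} Write $a(t)=\diag(a_1,a_2,a_3)$ and $h_0a(t)=pk$, and put $\tau=x+iy:=mi$. Comparing the first two rows, we find $\lambda^4=\sum_l a_l^{-2}$ and
\[
(1,-i,0)\,k=\lambda^{-1}j(m,i)\,\big(a_1,\,-\tau a_2,\,(\tau-1)a_3\big).
\]
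By \eqref{eq:kernel}, it follows that
\[
f(h_0a(t))=\lambda^{-6}\,\overline{\tau(1-\tau)}\,e_\tau .
\]
Put $w_l:=a_l^{-2}\lambda^{-4}$, so that $w_1+w_2+w_3=1$ and $w_1w_2w_3=\lambda^{-12}$. The vector $(1,-i,0)k$ is isotropic, so $1/w_1+\tau^2/w_2+(1-\tau)^2/w_3=0$. This means that
\[
x=\frac{w_2}{w_2+w_3},\qquad y^2=\frac{x(1-x)}{w_1}.
\]
Thus $t\mapsto\tau$ is a bijection onto the ideal triangle $\mathcal T$ with vertices $0,1,\infty$. Substituting, we obtain
\begin{equation}\label{eq:fnorm}
\|f(h_0a(t))\|^2=\lambda^{-6}\prod_{l=1}^3(1-w_l),\qquad
\lambda^{-6}\,dt=\frac{dw_1\,dw_2}{12\sqrt{w_1w_2w_3}}=\frac{dx\,dy}{6y^2}.
\end{equation}

\emph{The two integrals.} We have $\prod(1-w_l)=\sum_{l<l'}w_lw_{l'}-w_1w_2w_3$. By Dirichlet's integral, the denominator in \eqref{eq:ratio} equals
\[
\frac{2\pi}{12}\Big(\frac15-\frac1{105}\Big)=\frac{2\pi}{63}.
\]
By \eqref{eq:kernel}, the numerator equals $\int_0^\infty4\xi^2|\mathcal J(\xi)|^2\,d\xi$, where
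\[
\mathcal J(\xi):=\int_{\mathcal T}\tau(1-\tau)e^{i\xi\tau}\,\frac{dx\,dy}{6y^2}.
\]
The function $z:=x+ix(1-x)/y$ is bounded on $\mathcal T$ and satisfies $\partial z/\partial\bar\tau=\tau(1-\tau)/(2y^2)$. It equals $0$ and $1$ on the two vertical sides, and $\tau$ on the semicircle. Green's theorem gives
\[
\mathcal J(\xi)=\frac1{6i}\Big(\int_0^1\tau e^{i\xi\tau}\,d\tau+\int_1^{1+i\infty}e^{i\xi\tau}\,d\tau\Big)=\frac{e^{i\xi}-1}{6i\,\xi^2}.
\]
So the numerator is $\frac19\int_0^\infty(2-2\cos\xi)\,\xi^{-2}\,d\xi=\pi/9$. Hence $c_0=7/2$, and \eqref{eq:c0} gives the result.
\end{proof}

\section{Completing the proofs}\label{s:end}

Let $\mathcal Z$ be a centred normal variable with variance $\sigma_\phi^2/(n-1)!$. By Propositions \ref{p:var} and \ref{p:cum}, all cumulants of $L^{(1-n)/2}P(\Sigma_\eps)$ converge to those of the centred normal law with variance $v_\eps\sigma_\phi^2$. This implies convergence in distribution. We let $\eps\to0$ and use the last part of Proposition \ref{p:var}. The outcome is
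\begin{equation}\label{eq:all}
\bE\,\Psi\big(L^{(1-n)/2}P_\phi\big)\longrightarrow\bE\,\Psi(\mathcal Z)
\end{equation}
for every bounded Lipschitz function $\Psi$, and also for $\Psi(x)=x^2$.

It remains to replace $\cM_D$ by $\cM_D^*$.

\begin{lem}\label{l:prim}
We have $|\Gamma\backslash\cM_D^*|\gg|\Gamma\backslash\cM_D|$.
\end{lem}

\begin{proof}
A prime $p$ divides the $i$-th column of $g$ exactly when $\bZ^ng\subset\{v:\ p\mid v_i\}$. So the ratio of the two cardinalities is a product of local factors over $p^j\,\|\,D$. By \eqref{eq:count}, each factor is at least
\[
1-n\,\cN_n(p^{j-1})/\cN_n(p^j)=1-O(p^{-2}).
\]
Each factor is also $\gg p^{1-n}$. Indeed, the lattices defined by $v_1+b_2v_2+\dots+b_nv_n\equiv0\bmod p^j$, with all $b_i\equiv1\bmod p$, lie in none of the sets $\{v:\ p\mid v_i\}$. These two bounds show that the product is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
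Write $\bE_D$ and $\bE_D^*$ for the averages over $\Gamma\backslash\cM_D$ and $\Gamma\backslash\cM_D^*$. The period $P_\phi(g)$ does not change when a column of $g$ is multiplied by a positive integer. M\"obius inversion in each column therefore gives
\[
\bE_D^*\,\Psi\big(L^{(1-n)/2}P_\phi\big)=\sum_{d_1\cdots d_n\mid D}w_D(d_1,\dots,d_n)\ \bE_{D/(d_1\cdots d_n)}\Psi\big(L^{(1-n)/2}P_\phi\big),
\]
with weights that do not depend on $\Psi$ and sum to $1$. By \eqref{eq:count} and Lemma \ref{l:prim},
\[
|w_D(d_1,\dots,d_n)|\ll(d_1\cdots d_n)^{1-n},
\]
which is summable because $n\ge3$.

Let $\Psi$ be as in \eqref{eq:all}. The averages on the right are then uniformly bounded. For fixed $d_1,\dots,d_n$ they tend to $\bE\,\Psi(\mathcal Z)$, since $\ln(D/(d_1\cdots d_n))\sim L$. So the left side has the same limit. The positivity of $\sigma_\phi$ is Proposition \ref{p:maass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
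Apply Theorem \ref{th:2} to the form \eqref{eq:phi}. By Proposition \ref{p:harm}, the limiting variance is $\sigma_\phi^2/2=\frac34\|\omega\|^2$.
\end{proof}

\end{document}
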